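\documentclass[aps,pre,onecolumn,10pt]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Spin-glass order in the ground state of the two-dimensional quantum Edwards-Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ground state of the square-lattice Edwards-Anderson model with Gaussian nearest-neighbor couplings is proved to have spin-glass long-range order when the transverse field is weak enough. The critical field, so far estimated by finite-size scaling of numerical data, is therefore strictly positive. We also determine the fate of the weight at zero overlap in this regime. For every $\epsilon>0$, and for all fields below a threshold that depends only on $\epsilon$, the weight of the spin-overlap distribution in $|q|\le1-\epsilon$ decays at least as a power of the system size. The proof is a multiscale analysis of two replicas in imaginary time. It needs neither a spectral gap nor a domain-wall tension, and it applies to all independent couplings with uniformly bounded densities.
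\end{abstract}

\maketitle

\section{Introduction}

Whether glassy order survives quantum fluctuations in a short-range magnet is a basic question in the theory of disordered systems. The two-dimensional Edwards-Anderson (EA) model in a transverse field $\Gamma$ is a particularly delicate case. Its order is believed to be destroyed by any positive temperature, but to persist in the ground state up to a critical field $\Gamma_c>0$.

The evidence for this picture is numerical. Path-integral simulations have located the transition~\cite{RY,King,Bernaschi}. Brodoloni and Pilati~\cite{BP} worked directly at zero temperature, with Gaussian couplings and up to $100$ spins, and found $\Gamma_c=1.98(7)$. Below this field they observed a large weight at zero overlap. They left open whether it persists in the thermodynamic limit, as replica symmetry breaking would require. A recent tensor-network study of similar sizes gives $\Gamma_c\simeq2.12$~\cite{GL}. These estimates assume a scaling form, and they cannot exclude that order is lost at larger distances.

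The closest rigorous results concern other models or the other phase. Leschke, Manai, Ruder, and Warzel proved weak-field order in the mean-field Sherrington-Kirkpatrick model~\cite{LMRW}. Manai and Warzel proved the absence of order at strong field, in a class that includes EA models with bounded couplings~\cite{MW}. Yin and Lucas proved ferromagnetic order in two-dimensional random-bond models with sufficiently biased couplings~\cite{YL}. Their argument needs long domain walls to cost an energy proportional to their length. In the EA model, large regions can be overturned at a cost negligible compared with their boundary~\cite{Chatterjee}.

In this article we prove that $\Gamma_c>0$ for the Hamiltonian of Ref.~\cite{BP}, with no added field or interaction. We also prove that, at weak field, the weight near zero overlap vanishes in the thermodynamic limit. Our threshold field is very small, so we do not improve the numerical value of $\Gamma_c$ or the critical exponents.

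The idea is the following. Averaged over a long imaginary time, the bond variables of two replicas agree. If the replicas are nevertheless separated by a large domain wall, this wall is hidden from the time averages. We show that hidden walls on one scale force many more hidden walls on a smaller scale, all during one shorter time interval. On the smallest scale a wall can only be hidden by spin flips. The iteration produces more simultaneous flips than a weak field can supply.

Section~\ref{methods} introduces the model and the probabilistic estimates. Section~\ref{results} states the theorem and carries out the multiscale argument. Consequences and limitations are discussed in Section~\ref{conclusions}.

\section{Models and Methods}
\label{methods}

\subsection{Hamiltonian and replica overlap}

On an $L\times L$ lattice with open or periodic boundaries, consider
\begin{equation}
\hat H=-\sum_{\langle i,j\rangle}J_{ij}\sigma_i^z\sigma_j^z-\Gamma\sum_i\sigma_i^x ,\qquad 0<\Gamma\le1 .
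\label{H}
\end{equation}
The couplings are independent, and each has a probability density bounded by one. This includes the Gaussian law $\mathcal N(0,1)$. Any other bound on the densities reduces to this one by a change of energy unit.

The ground state $\psi$ is unique and positive in the computational basis. Draw two configurations $x^a,x^b$ independently from $\psi^2$. Their overlap on a set $B$ of sites is $q_B=|B|^{-1}\sum_{i\in B}x_i^ax_i^b$, and $q$ is the overlap on the whole lattice. We write $P(q)$ for its disorder-averaged distribution and $[\langle q^2\rangle]$ for its second moment.

The estimates of this section hold for any finite set of sites in $\mathbb Z^2$, with any subset of the nearest-neighbor bonds and with any further bonds added. The \emph{bonds of a region} are the nearest-neighbor bonds with both ends in it.

\subsection{Imaginary-time paths}

We use the standard Feynman-Kac representation~\cite{AKN}. For given $J$, each replica is a stationary process with marginal $\psi^2$. A path on $[0,T]$ has weight
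\[
\psi(x(0))\,\psi(x(T))\,\Gamma^{\#\text{flips}}\exp\Big(TE_0+\int_0^T\sum_eJ_e\sigma_e(s)\,ds\Big),
\]
where $E_0$ is the ground-state energy and $\sigma_e=x_ix_j$ for $e=\langle i,j\rangle$. Let $X=(x^a,x^b)$ be two independent paths. The symbols $\PP$ and $\E$ refer to the joint law of $J$ and $X$, while $\PP_J$ and $\E_J$ refer to fixed couplings.

For a time interval $W$, let $p^{a,W}$ and $p^{b,W}$ be the vectors of time averages of the bond variables. We set
\[
d_e=\tfrac12(\sigma_e^a-\sigma_e^b),\qquad d^W=\tfrac12(p^{a,W}-p^{b,W}).
\]
The function $\Phi(J)=-E_0(J)$ is smooth and convex, and its partial derivatives lie in $[-1,1]$. For either replica, any fixed vector $b$, and any set $A$ of bonds,
\begin{align}
\E_J\,e^{|W|\,b\cdot p^W}&\le e^{|W|(\Phi(J+b)-\Phi(J))},\label{tilt}\\
\E\det\Phi''_A(J+b)&\le2^{|A|},\label{det}\\
\E\,(d_e^W)^2&\le1/|W|,\label{var}\\
\PP_J(k\text{ given spins all flip in }W)&\le(\Gamma|W|)^k.\label{flips}
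\end{align}
Here $\Phi''_A$ is the Hessian in the variables $J_A$.

The left side of~\eqref{tilt} equals $\langle\psi|e^{-|W|(\hat H(J+b)-E_0(J))}|\psi\rangle$, which gives the bound. For~\eqref{det}, the gradient in $J_A$ is one-to-one where the Hessian is nonsingular, and its image lies in $[-1,1]^A$. Hence the determinant integrates to at most $2^{|A|}$. Equation~\eqref{var} follows from~\eqref{det}, because $\partial^2\Phi/\partial J_e^2$ is the integral over all times of the nonnegative autocovariance of $\sigma_e$. Finally, the mean product of the $k$ flip numbers is $\Gamma^k$ times an integral over $W^k$ of correlations of $\sigma^x$, and these are at most one.

The next estimate limits the speed of collective motion. It uses the exponential conjugation method of Davies~\cite{Davies}. Let $\nabla_iF$ be the change of $F(X)$ when one spin $i$ of either replica is flipped. We call $F$ a \emph{test} if $|\nabla_iF|\le1$ everywhere. Its \emph{action} between times $s<s'$ is
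\[
\mathcal A(F;s,s')=F(X(s'))-F(X(s))-\int_s^{s'}\sum_i|\nabla_iF(X(v))|^2dv .
\]

\begin{lemma}\label{action}
Take finitely many tests, each with a time interval in $[0,T]$. Suppose that any two depend on disjoint sets of spins or have nonoverlapping intervals. Then, for every set $c$ of two-replica configurations,
\[
\E_J\big[1_c(X(0))\,1_c(X(T))\,e^{\sum\mathcal A}\big]\le\PP_J(X(0)\in c).
\]
\end{lemma}

\begin{proof}
Let $F_s$ be the sum of the tests active at time $s$, and let $\hat H_2$ be the two-replica Hamiltonian. The left side is the expectation, in the vector $1_c\,\psi\otimes\psi$, of an evolution operator. Its generator is obtained from $2E_0-\hat H_2$ by multiplying each off-diagonal entry by $e^{\nabla_iF_s}$ and subtracting $\sum_i|\nabla_iF_s|^2$ from the diagonal. In the symmetric part, the off-diagonal entries increase by $\Gamma(\cosh\nabla_iF_s-1)\le|\nabla_iF_s|^2$. The diagonal term dominates this increase. The symmetric part is thus nonpositive, and the evolution is a contraction.
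\end{proof}

Let $I_1,I_2,\dots$ be nonoverlapping intervals of length $\theta\ge1$, and let $W_k\subset I_k$ be subintervals. For any vectors $a_k$ on nearest-neighbor bonds,
\begin{equation}
\E_J\exp\sum_ka_k\cdot(d^{W_k}-d^{I_k})\le\exp\Big(16\,\theta\sum_k|a_k|^2\Big).
\label{subgauss}
\end{equation}
Indeed, a component with $|a_e|>1/4$ contributes at most $2|a_e|\le8a_e^2$. The remaining components define tests $\pm a\cdot d$ with $\sum_i|\nabla_iF|^2\le16|a|^2$. Jensen's inequality replaces the time averages by fixed times, and Lemma~\ref{action} applies.

\subsection{Regions with several independent slow fluctuations}

From now on $h$ is a large power of two, and all lengths and times are at most $h^C$. Constants $C$ and terms $o(1)$ may depend on fixed exponents and on the parameter $\epsilon$ of the theorem. They never depend on $\Gamma$, on the volume, or on the number $S$ below. A \emph{$w$-square} is a $w\times w$ block of sites with its corner in $(w/2)\mathbb Z^2$, where $w$ is a power of two. The $w$-squares fall into four classes, each consisting of disjoint squares.

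Consider an event defined for each region $Q$ in some class, with all times and other parameters fixed. We call it \emph{negligible} if the following holds for every integer $g$, once $h$ is large enough: for all $S\ge1$ and all disjoint $Q_1,\dots,Q_S$, the event occurs in every one of them with probability at most $h^{-gS}$.

Fix a time interval $I$ of length $\theta$, called a \emph{slot}, and divide it into $Z\ge h^2$ equal parts. A \emph{window} is a union of consecutive parts. Put
\[
y_e^W=d_e^W-d_e^I\in[-2,2].
\]
A $w$-square is \emph{$r$-rich} in $I$, at resolution $Z$, if bonds $e_1,\dots,e_r$ of the square can be chosen one after another, each among at least $w/Z$ candidates, so that every resulting sequence admits windows $W_1,\dots,W_r$ with
\[
\big|\det(y_{e_i}^{W_k})\big|\ge\lambda:=e^{-\sqrt{\ln h}} .
\]
We will show that rich squares are scarce. The disorder enters through the following lemma, which is in the spirit of the Wegner and Minami estimates of localization theory~\cite{Wegner,Minami}.

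We use three facts about a convex body $K\subset\R^m$~\cite{Schneider}. The Blaschke-Santal\'o inequality gives $z\in K$ with $\vol(K)\vol((K-z)^\circ)\le(2\pi e/m)^m$, where $\circ$ denotes the polar body. The Rogers-Shephard inequality gives $\vol(K-K)\le4^m\vol K$. Lastly,
\begin{equation}
\vol(K+[0,s]^m)=\sum_As^{m-|A|}\vol K_A ,
\label{steiner}
\end{equation}
where $K_A$ is the projection on the coordinates in $A$.

\begin{lemma}\label{volume}
Let $f$ be convex on $\R^m$, with partial derivatives in $[-1,1]$. Let $K(J)$ be the set of $p$ such that $f(J')\ge f(J)+p\cdot(J'-J)-\delta$ for all $J'$. Then $G=\{J:\vol K(J)\ge v\}$ has Lebesgue measure at most $(C\delta/m)^m/v^2$.
\end{lemma}

\begin{proof}
For $J\in G$, take $z$ as in the Blaschke-Santal\'o inequality and set $K'(J)=(K(J)+z)/2\subset[-1,1]^m$. Suppose $p\in K'(J)\cap K(J')$. Adding the two defining inequalities gives $(k-p)\cdot(J'-J)\le2\delta$ for all $k\in K(J)$. Since $K(J)-p\supset(K(J)-z)/2$, we get $J'-J\in4\delta(K(J)-z)^\circ$. Thus each $p$ belongs to $K'(J)$ for a set of $J\in G$ of measure at most $(C\delta/m)^m/v$. Integrate over $p$ and use $\vol K'(J)\ge2^{-m}v$.
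\end{proof}

\begin{lemma}\label{rich}
Fix $r$ and an interval $\Lambda$ of length $\Theta\ge\theta\ge w$. Allow as slots the subintervals of length $\theta$ that start a multiple of $\theta/h$ after the start of $\Lambda$. Assume
\begin{equation}
\frac{\ell^2}{w\theta}\left(Z^8\,\frac{\Theta^2}{\theta^2}\,\frac w\theta\right)^r\le1 .
\label{cond}
\end{equation}
For rectangles with sides at most $\ell$, the following event is negligible: the rectangle contains $Z^6\theta/w$ disjoint $w$-squares, each $r$-rich in some slot.
\end{lemma}

\begin{proof}
Suppose that the event occurs in $S$ disjoint rectangles with probability greater than $h^{-gS}$. Let $\PP^*$ be the conditioned law, extended by the random choices below.

\emph{Sampling.} In each rectangle, divide the rich squares into $g$ groups of at least $Z^6\theta/(2gw)$ squares. From each group choose a square uniformly, and then choose $r$ bonds uniformly among the successive candidates. This gives $gS$ blocks, independent given the path, with $m=rgS$ distinct bonds in total. Given the path, a block uses any specified bond with probability at most $C/(Z^5\theta)$.

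The matrices $(y_{e_i}^{W_k})$ form a block-diagonal $m\times m$ matrix $B$, with $|\det B|\ge h^{-o(m)}$. Each column has a label $l$, namely its slot and window. The number of possible labels is $\Sigma\le Z^3\Theta/\theta$. The columns of one block have distinct labels.

For each column draw $\xi$ uniformly in $[0,1]$, and then a coin $x\in\{0,1\}$ with mean $\xi$. Let $\omega_l$ record the columns with label $l$ and coin $1$, together with their bonds and their entries rounded to precision $1/h$. Define a vector on all bonds of the rectangles by
\[
z^l=\E^*(y^l\mid J,\omega_l).
\]

\emph{Two entropy bounds.} The full record $\omega=(\omega_l)_l$ takes at most $h^{CS}$ values, and the conditioning has density at most $h^{gS}$. So if $\E_Je^{G_\omega}\le1$ for each fixed $\omega$, Jensen's inequality gives
\begin{equation}
\E^*G_\omega\le\kappa:=CS\ln h .
\label{entropy}
\end{equation}
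Divide the labels into at most $hZ^2$ classes, each with nonoverlapping slots. In each class apply~\eqref{entropy} to~\eqref{subgauss}, with $a_l=z^l/(32\theta)$. This gives
\begin{equation}
\sum_l\E^*|z^l|^2\le CZ^3\theta\kappa .
\label{zsmall}
\end{equation}

Next define the nonnegative convex function
\[
\mathcal I(p)=\sup_b\{b\cdot p-\Phi(J+b)+\Phi(J)\}.
\]
Apply~\eqref{entropy} to~\eqref{tilt}, with a nearly optimal $b$. For either replica and any window $W$, the vector $\E^*(p^W\mid J,\omega_l)$ then has $\E^*\mathcal I\le\kappa Z/\theta$. By convexity,
\begin{equation}
\sum_lz^l=\Sigma\,(p-p'),\qquad \E^*\big(\mathcal I(p)+\mathcal I(p')\big)\le2\kappa Z/\theta ,
\label{lowenergy}
\end{equation}
where $p$ and $p'$ are averages of such vectors.

\emph{The coins act almost linearly.} On the sampled bonds write $z^l=Bx^l+\rho^l$, where $x^l$ keeps only the coins with label $l$. In a block that contributes to $\omega_l$, the entries of $\rho^l$ are at most $1/h$.

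In any other block $\rho^l=z^l$, and $\omega_l$ equals the record made from the remaining blocks. Given the path, that record is independent of the block, and it equals $\omega_l$ with probability at least $1/2$. So this case contributes at most $C/(Z^5\theta)$ times the mean square norm of $z^l$ on the block's rectangle. With~\eqref{zsmall} we obtain
\[
\sum_l\E^*|\rho^l|^2\le Cm/h^2 .
\]
Now fix $J$, the path, and the sample. The vectors $\rho^l$ depend on disjoint sets of coins, so their variances add. Hence $\sum_lz^l=Bx+c+\rho$, where $c$ does not depend on the coins and $\E^*|\rho|^2\le Cm/h^2$.

\emph{A large projection.} Let $K=\{p:\mathcal I(p)\le\delta\}$, with $\delta=C\kappa Z/\theta$. Average the last identity and~\eqref{lowenergy} over the coins at fixed $\xi$, and use the inequalities of Jensen and Markov. With $\PP^*$-probability at least $1/2$, for half of all $\xi\in[0,1]^m$, the point $B\xi+c$ is within $C\sqrt m/h$ of the projection of $\Sigma(K-K)$ on the sampled bonds.

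Let $\mathcal C$ be the part of this projection within distance $C\sqrt m$ of $c$. A ball of radius $C\sqrt m/h$ is covered by $C^m$ cubes of side $1/h$. Therefore~\eqref{steiner} gives
\[
h^{-o(m)}\le\sum_Ah^{-(m-|A|)}\vol\mathcal C_A .
\]
Every $\vol\mathcal C_A$ is at most $C^m$. So some $A$ has $|A|=(1-o(1))m$ and $\vol\mathcal C_A\ge h^{-o(m)}$. By the Rogers-Shephard inequality,
\begin{equation}
\vol K_A\ge\Sigma^{-m}h^{-o(m)}.
\label{large}
\end{equation}

\emph{Counting.} For a fixed list of $m$ bonds, the existence of such an $A$ depends only on $J$. Apply Lemma~\ref{volume} to $\Phi$ as a function of $J_A$, and sum over $A$. The probability is at most $(Z\Sigma^2/\theta)^mh^{o(m)}$.

A block has at most $4(\ell/w)^2(2w^2)^r$ possible lists of bonds. Given the path, each is chosen with probability at most $(2gw/Z^6\theta)(Z/w)^r$. Consequently
\[
\frac12\le h^{gS}\left[h^{o(1)}Z^{-6}\,\frac{\ell^2}{w\theta}\Big(\frac{Z^2\Sigma^2w}{\theta}\Big)^r\right]^{gS}\le h^{-10gS},
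\]
by~\eqref{cond} and $Z\ge h^2$. This is a contradiction.
\end{proof}

\subsection{Tests that depend on slow variables}

Lemma~\ref{action} concerns tests fixed in advance. We will need tests adapted to the path. This is allowed if they are built from approximate values of slow variables.

Fix a slot $I$ of length $\tau$, two subintervals $W_\pm$ of length $\tau_1$, and sides $u\le D$ with $16hD^2\le u^{9/4}$. A \emph{reading} of a $D$-square $Q$ consists of three vectors $\pi_0,\pi_+,\pi_-$ on its bonds, with entries in $[-1,1]$, and a number $\tilde q_B$ for each $u$-square $B\subset Q$. It is \emph{accurate} if every $\tilde q_B$ is within $1/h$ of $q_B$ at the start of $I$, and if, on the bonds of $Q$,
\begin{equation}
|\pi_0-d^I|^2+|\pi_+-d^{W_+}|^2+|\pi_--d^{W_-}|^2\le hD^2/\tau_1 .
\label{accurate}
\end{equation}

\begin{lemma}\label{reading}
Let a fixed measurable rule assign to each reading at most $h^C$ tests that depend only on the spins in $Q$. It is a negligible event that both of the following hold.
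\begin{enumerate}
\item[(a)] Each $q_B$ differs by at most $2u^{-1/4}$ between the two ends of $I$.
\item[(b)] For every accurate reading, one of its tests has action at least $h$ on a set of time pairs in $I$ of area at least one.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $S$ disjoint squares. They have at most $2SD^2$ bonds, and all vectors below live on these bonds. Fix a replica and one of the three intervals, say $W$, and write $p=p^W$. Put $\mu=D^{-2}$ and $\pi(b)=\nabla\Phi(J+b)$. Let $\varphi$ be the centered Gaussian density with variance $2\mu/|W|$ in each coordinate, and define
\[
\Pi(db)=\det\big(1+\mu\Phi''(J+b)\big)\,\varphi(b)\,db .
\]
Expanding in principal minors and using~\eqref{det}, its total mass satisfies $\E\|\Pi\|\le e^{4S}$.

The map $b\mapsto b+\mu(\pi(b)-p)$ is a diffeomorphism, since it is the gradient of a strongly convex function. Changing variables in $\int\varphi=1$ gives
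\[
1=\int e^{\frac12|W|\,b\cdot(p-\pi)-\frac14|W|\mu|p-\pi|^2}\,d\Pi .
\]
By the Cauchy-Schwarz inequality,
\[
1\le\Omega\int e^{-\frac12|W|\mu|p-\pi|^2}d\Pi,\qquad \Omega=\int e^{|W|\,b\cdot(p-\pi)}d\Pi .
\]
Convexity and~\eqref{tilt} give $\E_J\Omega\le\|\Pi\|$.

Put $G=h^{(g+1)S}$. Outside an event of probability $12e^{4S}/G$, we have $\Omega,\|\Pi\|\le G$ for all six choices of replica and interval. In that case each $\Pi$ gives mass at least $1/(2G)$ to
\[
\{b:|p-\pi(b)|^2\le CSD^2\ln h/\tau_1\}.
\]
For six such vectors $b$, the half differences between replicas satisfy~\eqref{accurate} in at least half of the squares.

To read the overlaps, partition their space into cubes of side $1/h$. Shift the partition uniformly at random, independently for each square. Let $\tilde q$ be the center of the cube occupied at the start of $I$. Under (a), the same cubes are occupied at the end of $I$ with probability at least $2^{-S}$ over the shifts.

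Let $\Xi$ be the integral, over the six measures $\Pi$ and over the shifts, of
\[
1_{\{\text{same cubes at both ends}\}}\prod_Q\Big(1+\sum_F\iint e^{\mathcal A(F;s,s')}ds\,ds'\Big).
\]
The sum runs over the tests assigned to the reading of $Q$. Once $J$, the vectors $b$, the shifts, and the cubes are fixed, so are the tests. Lemma~\ref{action}, summed over the cubes, gives $\E_J\Xi\le G^6h^{CS}$ whenever all $\|\Pi\|\le G$.

If (a) and (b) hold in every square, then outside the exceptional event $\Xi\ge(2G)^{-6}2^{-S}e^{hS/2}$. Markov's inequality completes the proof.
\end{proof}

\section{Results: spin-glass order at weak transverse field}
\label{results}

\begin{theorem}
There is an absolute constant $\gamma>0$ with the following property. For every $\epsilon\in(0,1/2)$ there are $\Gamma_0>0$ and $C<\infty$ such that the ground state of~\eqref{H} satisfies
\begin{equation}
\int_{|q|\le1-\epsilon}P(q)\,dq\le CL^{-\gamma}
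\label{main}
\end{equation}
for all $L$ and all $0<\Gamma\le\Gamma_0$. In particular, $\liminf_{L\to\infty}[\langle q^2\rangle]\ge(1-\epsilon)^2$.
\end{theorem}

We will apply the estimates of Section~\ref{methods} to many independent copies of the $L\times L$ system, placed side by side in $\mathbb Z^2$. From now on, every square is required to lie inside one copy.

\subsection{Scales and hidden domain walls}

The following exponents are not optimized. Set
\[
Y=h^{76},\qquad Z_1=Y^{10},\qquad Z_2=Z_1^{101},\qquad Z_3=Z_2^{101}.
\]
Define the integer $n$ by $h^n=Z_2^{10000}/Y^3$, and put $\gamma=n^{-3}$. To a large power of two $U$ associate
\[
h=h(U)=2^{\lfloor\gamma\log_2U\rfloor},\qquad T=T(U)=Uh^n,\qquad u=U/h^{5n}.
\]
One step of the argument passes from the length $U$ and the time $T$ to the length $u$ and the time $t=T(u)$. It uses the intermediate scales
\[
\tau=uZ_3^{100},\qquad D=\tau/Z_1^{100},\qquad R=\tau/Z_2^{100}.
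\]
These are ordered as $u\ll t\ll R\ll D\ll\tau\ll U\ll T$. Since $h^{1-1/n}\le h(u)\le h$ for large $U$, we have
\begin{equation}
\frac R{hY^3}\le t\le\frac R{Y^3},\qquad \tau Z_3^7\le U,\qquad \tau\le u\,h(u)^{2n}.
\label{scales}
\end{equation}

Fix a large constant $U_*$, depending on $\epsilon$. Starting from a top scale, iterate $U\mapsto u$ until the length first falls below $U_*^2$. Number the lengths from the bottom, so that $U_*\le U_0<U_*^2$ and $j\le C\ln\ln U_j$. Write $h_j=h(U_j)$ and $T_j=T(U_j)$. Define thresholds by
\begin{gather*}
\epsilon_j=\epsilon(1-2^{-j-1}),\qquad \beta_j=\tfrac14\sqrt{(\epsilon_j-\epsilon_{j-1})/20n},\qquad \zeta_0=\tfrac1{16},\qquad \alpha_0=\tfrac14\sqrt\epsilon,\\
\zeta_j=\frac{\zeta_{j-1}}{3\cdot2^{6n}},\qquad \alpha_j=\frac{\beta_j^{5n}\alpha_{j-1}}{6\cdot2^{6n}} .
\end{gather*}
They are all at least $\exp[-C(\ln\ln U_j)^2]$. For large $U_*$, any fixed power of them therefore exceeds $\lambda$, and is $h_j^{-o(1)}$.

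A square is \emph{$(\zeta,a)$-silent} on an interval $W$ if fewer than $a$ of its bonds have $|d_e^W|>\zeta$. A $U_j$-square $B$ is \emph{bad} on an interval of length $T_j$ if it is $(\zeta_j,\alpha_jU_j)$-silent there, and $|q_B|\le1-\epsilon_j$ at the start of the interval. This is our definition of a hidden wall.

A \emph{$j$-unit} is a rectangle with corners in $(U_j/2)\mathbb Z^2$ and sides at most $U_jh_j^{2n}$. It is \emph{bad} on an interval if it contains $h_j^{n+14}$ disjoint $U_j$-squares that are bad on that interval.

Fix $j\ge1$ and put $U=U_j$. Measure time from the start of a given interval of length $T$. A $j$-unit is \emph{regular} on this interval if none of the following events occurs.
\begin{enumerate}
\item[(E1)] A $u$-square $B$ in the unit has $|q_B(s)-q_B(0)|>u^{-1/4}$ at some multiple $s\le T$ of $t/h$.
\item[(E2)] The event of Lemma~\ref{rich} occurs in the unit or in a square inside it, for parameters that satisfy the hypotheses of that lemma. Here $r\in\{2,14n\}$ and $Z\in\{h^2,Z_1,Z_2,Z_3\}$. The numbers $w,\theta,\Theta$ are of the form $uh^i$ with $i\ge0$, and $\Lambda\subset[0,T]$ starts at a multiple of $\theta/h$.
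\item[(E3)] The event of Lemma~\ref{reading} occurs in a $D$-square of the unit, for the rule given in Section~\ref{crossing}. The slot lies in $[0,T]$, has length $\tau$, and starts at a multiple of $\tau/h$. The intervals $W_\pm$ are two of its $h^{37}$ equal parts.
\end{enumerate}
These events are all negligible. For (E1), use the tests $F=\pm u^{1/3}q_B$. They have $\sum_i|\nabla_iF|^2=8u^{-4/3}\le1/T$, so one of them has action at least $u^{1/12}-1\ge h$. Lemma~\ref{action} bounds the probability in $S$ units by $(h^Ce^{-h})^S$.

Call an interval \emph{short} if it has length $t$ and starts at a multiple of $t/h$. The core of the proof is the following deterministic statement.

\begin{proposition}
Let a $j$-unit be bad and regular on $[0,T]$. For each short interval $W\subset[0,T]$, one can choose disjoint $(j-1)$-units inside it that are bad on $W$, so that their total number, summed over $W$, is at least $h^{33}T/t$.
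\end{proposition}

We prove it in the next two subsections.

\subsection{Shortening the averaging time}
\label{descent}

The \emph{mass} of a family of squares is the sum of their sides. Keep exactly $h^{n+14}$ disjoint bad $U$-squares of the unit. Their mass is $\M=h^{14}T$.

\emph{A tree of squares.} Suppose that an $hw$-square has $|q|\le1-\epsilon'$ at time zero, and let $\epsilon''<\epsilon'<1/2$. Its $w$-squares form a $(2h-1)\times(2h-1)$ array. Suppose that $k<h$ of them have $|q|\le1-\epsilon''$. Each of the others has a majority sign of $x_i^ax_i^b$. Two such neighbors share half their sites, so their signs agree.

All rows and columns that avoid the $k$ squares therefore have one common sign. At most $k^2$ squares lie outside these rows and columns. Averaging over the $h^2$ squares of a tiling gives $\epsilon'\le\epsilon''+2k^2/h^2$. Thus in every case
\begin{equation}
k\ge h\sqrt{(\epsilon'-\epsilon'')/2},
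\label{iso}
\end{equation}
and at least a quarter of these squares are disjoint.

Apply this $5n$ times, lowering $\epsilon'$ by $(\epsilon_j-\epsilon_{j-1})/10n$ each time. In each bad $U$-square we obtain a tree of nested squares, with exactly $\lceil\beta_jh\rceil\le h$ disjoint children at every branching. The tree squares of any given side have mass at most $\M$.

The \emph{leaves} are $u$-squares with $|q(0)|\le1-(\epsilon_j+\epsilon_{j-1})/2$. Since (E1) fails, a leaf is bad on a short interval exactly when it is $(\zeta_{j-1},\alpha_{j-1}u)$-silent there. By Markov's inequality, at least half of the leaves are $(\zeta_j,2\alpha_j\beta_j^{-5n}u)$-silent on $[0,T]$.

\emph{The construction.} We run through $\theta=T,T/h,\dots,\tau$, which takes at most $6n$ steps. The \emph{cells} at stage $\theta$ are the tree squares of side $\min(U,\theta/h^{17})$. We maintain a set $\mathcal L$ of leaves of mass at least $\M h^{-o(1)}$.

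Each cell that meets $\mathcal L$ is assigned a slot of length $\theta$. The slot starts at a multiple of $\theta/h$ and lies inside the slot of the previous stage. Each leaf of $\mathcal L$ is $(\zeta,a)$-silent on the slot of its cell. Initially the slot is $[0,T]$, and $\mathcal L,\zeta,a$ are as in the previous paragraph. Both $\zeta$ and $a$ double at every step.

Since (E2) fails, the following bounds hold at every stage. Richness always refers to the slot of the cell.
\begin{enumerate}
\item[(i)] The cells that are $14n$-rich at resolution $h^2$ have mass at most $\M/h$.
\item[(ii)] If $\theta\ge U/h^{14}$, the leaves that are $2$-rich at resolution $h^2$ have mass at most $\M/h$.
\item[(iii)] If $\theta Z^7\le U$ and $w\le\theta/Z^{100}$, the $w$-squares inside cells that are $2$-rich at resolution $Z$ have mass at most $4\M/Z$.
\end{enumerate}

For (i) and (ii), use the whole unit and one slot at a time, so that $\Theta=\theta$. The left side of~\eqref{cond} is at most $h^{14n}h^{-14n}$ in (i), and at most $h^{74-n}$ in (ii). Each of the at most $hT/\theta$ slots contributes mass at most $h^{12}\theta$.

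For (iii), use the tree squares of side $\ell=\theta Z^7$. Each of them was a cell at the stage $\Theta=\ell h^{17}$, and we take its slot at that stage as $\Lambda$. The left side of~\eqref{cond} is $Z^{58}h^{68}w/\theta\le1$. There are at most $\M/\ell$ such squares, and each contributes mass at most $4Z^6\theta$.

\emph{One step.} Use resolution $h^2$, and let $w$ be the side of a cell. Discard the $14n$-rich cells and the $2$-rich leaves. Then discard the cells whose remaining leaves have mass below $w/h$. This loses mass at most $C\M/h$.

In a remaining cell, consider the windows of length $\theta/h$, and let $W_0$ be the first one. A leaf that is not $(2\zeta,2a)$-silent on a window $W$ has more than $a$ bonds with $|y_e^W|>\zeta$. If half of the leaves are $(2\zeta,2a)$-silent on $W_0$, keep these and take $W_0$ as the new slot. Otherwise, in each of the other leaves select $\lceil a\rceil$ bonds with $|y_e^{W_0}|>\zeta$. At least $2w/h^2$ bonds are selected.

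We claim that a fraction $h^{-o(1)}$ of the selected bonds have nearly the same time dependence. Start from the empty matrix, with determinant one. Given a matrix $(y_{e_i}^{W_k})$, call a selected bond a candidate if adjoining it, together with some window, multiplies the absolute determinant by at least $\zeta^3$. The cell is not $14n$-rich. So some matrix of size below $14n$, built in this way, has fewer than $w/h^2$ candidates. For every other selected bond, the Schur complement formula gives
\[
\Big|y_e^W-\sum_kc_k(W)\,y_e^{W_k}\Big|<\zeta^3\quad\text{for all }W .
\]
The coefficients do not depend on $e$, and $|c_k(W)|\le C\zeta^{-42n}$. Round the finitely many numbers $y_e^{W_k}$. This divides these bonds into $h^{o(1)}$ groups, within which all $y_e^W$ agree to precision $3\zeta^3$. Take the largest group.

For any bond, $y_e^W$ averages to zero over the $h$ windows that tile the slot. It changes by at most $2/h$ when $W$ is shifted by one grid step. So there is a window $W$ on which one member of the group has $|y_e^W|\le2/h$. All members then have $|y_e^W|\le4\zeta^3$.

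A fraction $h^{-o(1)}$ of the leaves in the cell contain at least $u/h^2$ members of the group. Each such leaf is $(2\zeta,2a)$-silent on $W$. Otherwise it would have more than $a$ bonds $e'$ with $|y_{e'}^W|>\zeta$. Together with any member $e$, these give
\[
|y_e^{W_0}y_{e'}^W-y_e^Wy_{e'}^{W_0}|\ge\zeta^2-8\zeta^3\ge\lambda ,
\]
so the leaf would be $2$-rich. Keep these leaves, and assign the slot $W$ to the cells of the next stage inside the present cell. This completes the step.

At the last stage $\theta=\tau$, our choice of thresholds allows us to take
\[
\zeta=\zeta_{j-1}/3,\qquad a=\alpha_{j-1}u/3 .
\]
Call a tree square of side $D$ \emph{retained} if it has the following three properties:
\begin{itemize}
\item it contains at least $D/(hu)$ leaves of $\mathcal L$;
\item it is not $2$-rich at resolution $Z_1$;
\item its $2$-rich $R$-squares, at resolution $Z_2$, and its $2$-rich $u$-squares, at resolution $Z_3$, have total mass at most $D^2/\tau$.
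\end{itemize}
By (iii), the last two conditions exclude mass at most $C\M/Z_1$. The retained squares therefore have mass at least $\M h^{-o(1)}$.

\subsection{Multiplication of hidden walls}
\label{crossing}

The previous step finds one time at which a leaf is silent. We now show that there must be many such times. Otherwise many bonds would reverse through a few sharp jumps, and this would give some test a large action.

\begin{lemma}\label{many}
For each retained square, there are at least $h^{34}D/u$ pairs consisting of a $u$-square inside it and a short interval of its slot on which that $u$-square is bad.
\end{lemma}

\begin{proof}
Suppose there are fewer pairs. We show that (E3) occurs. The short intervals that partition the slot will be called \emph{tiles}. By~\eqref{scales}, all short intervals are windows at resolution $Z_3$.

\emph{1. A gap around zero.} Consider a $u$-square with these properties:
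\begin{equation}
\begin{gathered}
\text{it is not $2$-rich, it is $(2\zeta,2a)$-silent on the slot,}\\
\text{and }|q|\le1-\epsilon_{j-1}\text{ at the start of each short interval.}
\end{gathered}
\label{prop}
\end{equation}
If it is not bad on a short interval $W'$, more than $a$ of its bonds have $|y_{e'}^{W'}|>\zeta$. Let $v$ be $\zeta$ or $\zeta^2/10$. Suppose that a bond $e$ has $|y_e^W|\ge v$ on some window, and $|y_e^{W'}|\le v\zeta/4$ on such a $W'$. Then $e$ and $e'$ give a determinant of size at least $v\zeta/2\ge\lambda$. Hence, with fewer than $u/Z_3$ exceptions, the bonds of the square satisfy
\begin{equation}
\max_W|y_e^W|\ge v\ \Longrightarrow\ |y_e^{W'}|>v\zeta/4\ \text{ on every short $W'$ on which the square is not bad.}
\label{gap}
\end{equation}
Between consecutive short intervals, $y_e$ changes by at most $2/h$. A bond with this gap therefore keeps its sign along every run of short intervals on which its square is not bad.

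\emph{2. Many bonds reverse.} At least $D/(2hu)$ leaves of $\mathcal L$ are not $2$-rich and are bad on at most $h^{36}$ short intervals. They satisfy~\eqref{prop}. Each of them has at least $a/2$ bonds that have the gap~\eqref{gap} with $v=\zeta$.

For such a bond, $y_e$ averages to zero over the tiles. Each sign thus occupies a fraction at least $\zeta^2/20$ of them. There are at most $h^{36}+1$ runs. So among the $h^{37}$ equal parts of the slot there are $W_+$ and $W_-$ with
\begin{equation}
\pm y_e^{W_\pm}\ge\zeta^2/4 .
\label{reverse}
\end{equation}
There are at most $h^{74}$ choices of $(W_+,W_-)$. We can fix one for which at least $D/(2h^{75}u)$ leaves each have $2u/Y$ bonds that satisfy~\eqref{reverse}.

\emph{3. The rule.} A \emph{pattern} in a $D$-square consists of $D/(RY)$ disjoint $R$-squares. Each of them contains $R/(uY)$ disjoint $u$-squares, and each of those has $u/Y$ \emph{marked} bonds. There are $V=D/Y^3$ marked bonds in total. The $R/Y^2$ marked bonds of one $R$-square form a \emph{chunk}.

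A pattern \emph{fits} a reading if:
\begin{itemize}
\item each of its $u$-squares has $|\tilde q|\le1-\epsilon_{j-1}-2/h$;
\item each of its $u$-squares has fewer than $3a/2$ bonds with $|\pi_{0,e}|>3\zeta/2$;
\item each marked bond has $\pm(\pi_{\pm,e}-\pi_{0,e})\ge\zeta^2/8$.
\end{itemize}
The rule takes the first fitting pattern in a fixed order, if there is one. Put $\eta=\zeta^3/40$ and $\chi(z)=\max(-1,\min(z,1))$. For the chunks $c$ of this pattern, define
\[
Y_c(X)=\frac1{|c|}\sum_{e\in c}\big(d_e(X)-\pi_{0,e}\big),\qquad f(X)=\sum_c\frac{|c|}V\,\chi\big(4Y_c(X)/\eta\big).
\]
The assigned tests are $\pm h^2Y_c$ and $\pm h^2f$. One flip changes at most one $Y_c$, by at most $4/|c|$. So these functions are tests, and
\begin{equation}
\sum_i|\nabla_iY_c|^2\le\frac{C}{|c|},\qquad \sum_i|\nabla_if|^2\le\frac{C}{\eta^2V^2}\sum_c|c|\,1_{\{|Y_c|<\eta/2\}} .
\label{grad}
\end{equation}

\emph{4. Errors in the reading.} Take any accurate reading. Call a bond \emph{misread} if one of its three entries has an error above $1/h$. By~\eqref{accurate}, their number is at most
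\[
m_*=h^{40}D^2/\tau=h^{40}D/Z_1^{100}.
\]
From the leaves of step 2, delete those with at least $u/Y$ misread bonds. At least $D/(4h^{75}u)$ leaves remain. They lie in at most $D/R$ tree squares of side $R$, each with at most $R/u$ leaves. So at least $D/(RY)$ of these squares contain $R/(uY)$ remaining leaves. Hence a fitting pattern exists.

In the pattern chosen by the rule, call a marked bond \emph{faulty} if:
\begin{itemize}
\item it is misread;
\item its $u$-square has at least $u/Y$ misread bonds;
\item its $u$-square is $2$-rich; or
\item none of these holds, but it is an exception to~\eqref{gap} with $v=\zeta^2/10$.
\end{itemize}
A $u$-square of the pattern outside the second and third cases satisfies~\eqref{prop}. Each case accounts for at most $m_*$ marked bonds. Every nonfaulty bond has $\pm y_e^{W_\pm}\ge\zeta^2/10$. It also has $|y_e|>\eta$ on each short interval on which its square is not bad.

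For $k=1,2$, divide the slot into \emph{$k$-periods} of length $t_k=\tau/Z_k$. A marked bond is \emph{unsettled} in a period if its square is bad on some short interval inside that period. By our assumption on the number of bad pairs,
\begin{equation}
\sum_{k\text{-periods}}\#\{\text{unsettled bonds}\}\le h^{34}D/Y\le Y^3V .
\label{unsettled}
\end{equation}
A nonfaulty settled bond has one sign on all tiles of the period. Take two such bonds with opposite signs. The two windows given by $W_+$ and by the period yield a determinant of size at least $\eta\zeta^2/5\ge\lambda$.

It follows that, in each $1$-period, one of the two signs is carried by fewer than $D/Z_1$ nonfaulty settled bonds. Likewise, in each $2$-period and in each $R$-square that is not $2$-rich, one sign is carried by fewer than $R/Z_2$ such bonds.

\emph{5. The reversal is quick.} By~\eqref{unsettled}, all but $hY^3$ of the $1$-periods have fewer than $V/h$ unsettled bonds. In each of these periods, all but $3V/h$ marked bonds are nonfaulty, settled, and of one common sign.

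Both common signs occur. Indeed, the exceptional periods fill less than a fraction $1/h$ of $W_\pm$, and $\pm y_e^{W_\pm}\ge\zeta^2/10$ for all nonfaulty bonds. We can therefore find two nonexceptional periods with opposite common signs, inside a union $I_*$ of consecutive $1$-periods with
\[
|I_*|\le2hY^3t_1 .
\]

Call a chunk \emph{clear} on a tile if, apart from a fraction $\eta/10$, its bonds are nonfaulty and have $|y_e|>\eta$ with one common sign. The time average of $Y_c$ over that tile then has this sign and modulus at least $0.7\eta$.

A chunk can fail to be clear in only three ways. Its $R$-square may be $2$-rich, or a fraction $1/h$ of its bonds may be faulty, or a fraction $1/h$ may be unsettled in the current $2$-period. Hence
\begin{equation}
\int_{I_*}\sum_c|c|\,1_{\{c\text{ not clear}\}}\,ds\le5hm_*|I_*|+hY^3Vt_2\le V^2/h^4 .
\label{unclear}
\end{equation}
The last step uses $m_*t_1=h^{40}D^2/Y^{10}$, $t_2=D/Y^{10}$, and $V=D/Y^3$.

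\emph{6. A test with large action.} There are two cases. First suppose that, for some chunk and some tile on which it is clear, with positive sign say, $Y_c<\eta/2$ for a total time of at least one. Since the average is at least $0.7\eta$, we also have $Y_c\ge0.6\eta$ for a total time of at least two. By~\eqref{grad} and $t/|c|\le1/Y$, one of the tests $\pm h^2Y_c$ has action at least
\[
h^2\eta/10-Ch^4/Y\ge h
\]
on a set of time pairs of area at least one.

In the other case, on every clear tile $Y_c$ has the common sign and modulus at least $\eta/2$, except for a total time below one. On each tile of the two periods from step 5, all but a fraction $30/(\eta h)$ of the chunks are clear with the common sign of that period. So $f\ge1/2$ during half of one period, and $f\le-1/2$ during half of the other. Moreover,~\eqref{grad} and~\eqref{unclear} give
\[
\int_{I_*}\sum_i|\nabla_if|^2ds\le\frac C{\eta^2V^2}\Big(\frac{V^2}{h^4}+\frac{V\tau}t\Big)\le\frac C{\eta^2h^4}.
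\]
One of the tests $\pm h^2f$ thus has action at least $h^2-C/\eta^2\ge h$, again on a set of area at least one.

This proves condition (b) of Lemma~\ref{reading}. Condition (a) holds because (E1) fails. So (E3) occurs, contrary to regularity.
\end{proof}

\begin{proof}[Proof of the Proposition]
By Lemma~\ref{many}, the cells of the last stage contain at least $h^{34-o(1)}\M/u$ bad pairs in total. There are at most $h^{17}\M/\tau$ cells, and each slot has at most $h\tau/t$ short intervals. For each cell and each short interval of its slot, keep the largest of the four disjoint classes of bad $u$-squares.

Put $k_0=h(u)^{n+14}\le h^{14}t/u$. Given $k$ occupied positions in a square array, one can cut out at least $k/(4k_0)-1$ disjoint rectangles with at least $k_0$ occupied positions each. To do so, sweep through the columns and close a strip as soon as it has $k_0$ positions. If it has $4k_0$ or more, replace it by segments of its last column.

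By~\eqref{scales}, the rectangles obtained in this way from the bad $u$-squares are bad $(j-1)$-units. Their total number is at least
\[
\big(h^{20-o(1)}-h^{18}\big)\M/t\ge h^{33}T/t .\qedhere
\]
\end{proof}

\subsection{Iteration and proof of the theorem}

Let $U$ be the power of two with $L/4<U\le L/2$, and let $B$ be any $U\times U$ block of the lattice. We claim that, for $U\ge U_*^2$ and small enough $\Gamma$,
\begin{equation}
\PP(|q_B|\le1-\epsilon)\le1/h(U).
\label{block}
\end{equation}
Suppose not. Take $U=U_{j_*}$ as the top scale, and write $\bar h=h(U)$ and $\bar T=T(U)$.

\emph{The top scale.} By~\eqref{var} and Markov's inequality, $B$ fails to be $(\zeta_{j_*},\alpha_{j_*}U)$-silent on $[0,\bar T]$ with probability at most $\bar h^{-n+o(1)}$. So $B$ is bad with probability at least $1/(2\bar h)$.

The \emph{type} of an event (E1)--(E3) consists of all its data except the position of its region. Choose a constant integer $A$ such that there are at most $h_j^A/2$ types at each scale $j$. Define
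\[
K_{j_*}=\bar h^{A+1},\qquad K_{j-1}=h_jK_j .
\]
Take $K_{j_*}$ fixed disjoint units of side $U\bar h^{2n}$. Place an independent copy of the system in every $8U\times8U$ block of each unit, so that its copy of $B$ is a $U$-square. Each unit holds $\bar h^{4n}/64$ copies and needs only $\bar h^{n+14}$ bad ones. By the Chernoff bound, all the units are bad on $[0,\bar T]$ with probability at least $3/4$.

\emph{Admissible families.} At the top scale, only this fixed family is \emph{admissible}. For $j<j_*$, a family of $K_j$ disjoint $j$-units is admissible if all its members lie inside members of one admissible family at scale $j+1$. A $(j+1)$-unit contains at most $h_j^C$ possible $j$-units. The numbers $K_j\ln h_j$ decrease geometrically with $j$. So there are at most
\begin{equation}
h_j^{CK_j}
\label{families}
\end{equation}
admissible families at scale $j$.

\emph{Most units are regular.} Fix $j\ge1$, and put $h=h_j$ and $S=\lceil K_j/h^A\rceil\ge\bar h$. Suppose that half of the units in some admissible family are irregular, on some interval of length $T_j$ that starts at an integer time in $[0,\bar T]$. Then events of one type occur in $S$ disjoint regions.

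These regions lie inside an admissible family at scale $j'=\min(j+A,j_*)$. If $j'=j_*$, this family is fixed. Otherwise $K_{j'}\le S$, and by~\eqref{families} there are at most $h^{CS}$ choices for it. In both cases it contains at most $Sh^C$ possible regions. So there are at most $h^{CS}$ possible sets of $S$ regions. The choices of type and of starting time are absorbed in this bound, since $S\ge\bar h\ge\ln\bar T$.

The constant $C$ here does not depend on the exponent $g$ in the definition of negligible events. Taking $g\ge C+1$ bounds the probability by $h^{-S}\le2^{-\bar h}$. Now sum over $j$. With probability at least $3/4$, every admissible family with $j\ge1$ has at least half of its units regular, on every such interval.

\emph{Descent.} With probability at least $1/2$, this regularity holds and the top family is bad. Suppose that an admissible family at scale $j\ge1$ is bad on a common interval. Apply the Proposition to its regular units. There are at most $hT/t$ short intervals, so one of them carries at least $h^{32}K_j/2\ge K_{j-1}$ disjoint bad $(j-1)$-units. By induction, some admissible family at scale $0$ is bad on a common interval.

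\emph{The bottom scale.} A bad $U_0$-square must contain a spin flip during the interval. Otherwise the path is constant there, and fewer than $\alpha_0U_0$ bonds have $d_e\ne0$. The row-and-column argument used for~\eqref{iso} then gives $1-|q|\le2\alpha_0^2<\epsilon_0$, a contradiction.

Each of the $K_0$ units therefore contains a flip. A unit has at most $2U_0^2h_0^{4n}$ spins, counting both replicas. By~\eqref{flips} and~\eqref{families}, the probability that this happens for some admissible family and some integer starting time is at most
\[
(\bar T+1)\big(h_0^C\cdot2U_0^2h_0^{4n}\cdot\Gamma T_0\big)^{K_0}\le(C_*\Gamma)^{K_0}.
\]
Here we used $K_0\ge\bar h$ and $U_0<U_*^2$. The constant $C_*$ depends on $\epsilon$, but not on $L$. For $\Gamma\le1/(4C_*)$ the bound is at most $1/4$, whereas we found probability at least $1/2$. This contradiction proves~\eqref{block}.

\emph{The whole lattice.} Cover the lattice by an array of at most $64$ blocks of side $U$, such that neighbors share at least half of their sites. If all the blocks have $|q_B|>1-\epsilon$, their majority signs agree, and then $|q|>1-16\epsilon$. Since $h(U)\ge U^\gamma/2$, replacing $\epsilon$ by $\epsilon/16$ proves~\eqref{main} for large $L$. The remaining sizes are covered by increasing $C$. \hfill$\square$

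\section{Conclusions}
\label{conclusions}

We have proved that the two-dimensional quantum EA model with Gaussian couplings has a spin-glass phase at zero temperature. Throughout an interval $0<\Gamma\le\Gamma_0$, the equal-time spin-glass susceptibility $L^2[\langle q^2\rangle]$ grows in proportion to the volume. The order parameter tends to one as $\Gamma\to0$, even when the thermodynamic limit is taken first. Table~\ref{table} compares this result with earlier work.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Couplings & Statement & Status & Ref.\\ \hline
2D, $\mathcal N(0,1)$ & $\Gamma_c=1.98(7)$ & numerical & \cite{BP}\\
2D, $\mathcal N(0,1)$ & $\Gamma_c\simeq2.12$ & numerical & \cite{GL}\\
Mean field, Gaussian & glass order at weak field & proved & \cite{LMRW}\\
2D, strongly biased & ferromagnetic order at weak field & proved & \cite{YL}\\
2D, $|J_{ij}|\le J_*$ & no order for $\Gamma>8J_*$ & proved & \cite{MW}\\
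2D, $\mathcal N(0,1)$ or any bounded density & glass order at weak field & proved & this work\\ \hline
\end{tabular}
\caption{Results on ground-state order in random Ising models with a transverse field.}
\label{table}
\end{table}

For couplings uniform in $[-1,1]$, the theorem combines with Corollary~2.4 of Ref.~\cite{MW}, which gives $\langle q^2\rangle=O(L^{-2})$ for $\Gamma>8$. Both phases, and hence a quantum spin-glass transition, are then established in a nearest-neighbor planar model.

The theorem also answers, at weak field, the question about $P(q)$ raised in Ref.~\cite{BP}. No weight survives near $q=0$, and all of it moves into two narrow intervals near $q=\pm1$. The broad overlap distribution of the replica-symmetry-breaking scenario is thus excluded in this regime.

The proof has clear limits. The constants $\Gamma_0$ and $\gamma$ are extremely small, and the field $\Gamma=1.6$ at which $P(q)$ was simulated is not covered. We have not shown that each of the two peaks shrinks to a point at fixed $\Gamma$. A bounded density is needed in Eq.~\eqref{det} and in the use of Lemma~\ref{volume}, so binary couplings require a different idea.

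\end{document}
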